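\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Chord-arc curves in the universal Teichm\"uller space]{Chord-arc curves in the universal Teichm\"uller space form a contractible set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the subset $T_c$ of the universal Teichm\"uller space formed by the chord-arc curves is contractible in the BMO topology. In particular it is connected, which answers a question of Astala and Zinsmeister. We also prove that the Coifman--Meyer space of arclength parametrizations, whose topology is different, is contractible. A corollary is that every biLipschitz embedding of the line in the plane is the restriction of a composition of plane homeomorphisms with biLipschitz constants arbitrarily near $1$.
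\end{abstract}

\maketitle

\section{Introduction}

A Jordan curve through $\infty$ is a \emph{quasicircle} if it is the image of the real line under a quasiconformal map of the plane. The Riemann maps of its two sides differ on the line by a quasisymmetric map, called the \emph{welding} of the curve. In this way normalized quasicircles are the points of the universal Teichm\"uller space $T(\HH)$.

Thurston \cite{Th} realized every welding by an earthquake. Miyachi and \v{S}ari\'c \cite{MS} proved that the earthquake measure identifies $T(\HH)$ homeomorphically with the cone $ML_b(\HH)$ of bounded measured laminations, equipped with a Fr\'echet topology. Hence $T(\HH)$ is contracted to a point by scaling the earthquake measure, just as it is classically contracted by scaling a Beltrami coefficient. Scaling is also the natural tool for subspaces of $T(\HH)$ which are defined by a size condition on the coefficient. This paper concerns the best known subspace which is not of this kind.

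A locally rectifiable Jordan curve through $\infty$ is \emph{chord-arc} if the length of each bounded subarc is at most a fixed multiple of the distance between its endpoints. These curves are the biLipschitz images of the line. If $f$ maps the lower half-plane conformally onto one side of a chord-arc curve and fixes $\infty$, then $\log f'$ belongs to the Banach space $\mathrm{BMOA}$. The set $T_c$ of all these functions is open in $\mathrm{BMOA}$ \cite{Zi}. It lies in the BMO Teichm\"uller space $T_b$ of Astala and Zinsmeister \cite{AZ}, which consists of the points of $T(\HH)$ having a Beltrami coefficient $\mu$ with a Carleson condition.

The path $t\mapsto t\mu$ stays in $T_b$, but nothing keeps it in $T_c$. Indeed $T_c\neq T_b$ by Semmes \cite{Se1}, and $T_b$ contains curves of Hausdorff dimension greater than one by Bishop \cite{Bi}. Whether $T_c$ is connected was asked in \cite{AZ}, and the problem is recalled in \cite{AG} and \cite{WM}. Our main result determines the homotopy type of $T_c$. It also covers the larger space $\cC\subset\BMO(\R)$ of the functions $\log\gamma'$, where $\gamma$ is any parametrization of a chord-arc curve with $|\gamma'|\in A_\infty$ (see \S\ref{ss:log}).

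\begin{theorem}[The chord-arc space is contractible]\label{thm:main}
The spaces $T_c$ and $\cC$ are contractible. In particular, any two chord-arc curves are joined by a path of chord-arc curves along which $\log f'$ is continuous in $\mathrm{BMOA}$.
\end{theorem}

The connectedness problem has an older form, which goes back to Coifman and Meyer \cite{CM}. A chord-arc curve parametrized by arclength has derivative $e^{i\theta}$ for a canonical real function $\theta\in\BMO(\R)$ \cite{Da}. These functions form an open subset $\cA$ of the real BMO space. The natural bijection from $\cA$ to $T_c$ is not continuous, by Wei and Matsuzaki \cite{WM}. Thus the next theorem is not a formal consequence of the first.

\begin{theorem}[Arclength parametrizations]\label{thm:arc}
The space $\cA$ is contractible. In particular, it is connected.
\end{theorem}

The factorization problem asks whether a biLipschitz homeomorphism of the plane is a composition of homeomorphisms of small distortion. Freedman and He \cite{FH} studied it for logarithmic spirals, and David, Romney and Schul \cite{DRS} obtained a factorization outside a set of small measure. We do not settle this problem, but Theorem \ref{thm:arc} solves it along a line.

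\begin{theorem}[Factorization along a line]\label{thm:fact}
Let $\gamma:\R\to\C$ be a biLipschitz embedding and let $\eta>0$. There are $(1+\eta)$-biLipschitz homeomorphisms $G_1,\dots,G_n$ of $\C$ such that $\gamma=G_n\circ\dots\circ G_1|_{\R}$.
\end{theorem}

Theorem \ref{thm:main} and the homeomorphism theorem of \cite{MS} give the following statement about earthquakes.

\begin{corollary}[Chord-arc earthquakes]\label{cor:eq}
The bounded measured laminations whose earthquakes extend to weldings of chord-arc curves form a path connected subset of $ML_b(\HH)$ in the Fr\'echet topology.
\end{corollary}

As far as we know, the earlier results on these questions are local or concern weaker topologies. Semmes \cite{Se2} and MacManus \cite{Mac} showed that small Carleson perturbations preserve the chord-arc condition. The analytic structure of the three spaces is developed in \cite{CM,AZ,SW,WM}. Pardon \cite{Par}, extending Connelly, Demaine and Rote \cite{CDR}, unfolds any rectifiable Jordan curve by an expansive motion, but this gives continuity in the uniform topology rather than in BMO.

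We describe the idea of the proof. We cut the half-plane by nearly horizontal Lipschitz graphs into layers, each of which carries a small part of the Carleson measure of $\mu$. We group the layers in blocks of $N$. In every block at once, we switch $\mu$ off on a run of consecutive layers which grows with $t$. Where $\mu$ is on, the new curve is locally shaped like the given curve. Where $\mu$ is off, it is locally shaped like a line. A passage from one regime to the other may multiply lengths by a bounded factor. However, a block contains boundedly many passages, while only a fraction $O(1/N)$ of the line reaches the next block. For large $N$ the total length is therefore bounded by a geometric series.

The layers are a version of Carleson's corona construction. The estimate for a single passage is in the spirit of the work of Bishop and Jones \cite{BJ} and of Lacey, Sawyer and Uriarte-Tuero \cite{LSU} on maps which are conformal outside a sparse set. For Theorem \ref{thm:arc} we add a theorem of Garnett and Jones \cite{GJ} and a one-dimensional corrugation of Nash--Kuiper type.

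\section{Chord-arc curves and Beltrami coefficients}

\subsection{Notation}
Let $\HH^\pm$ be the upper and lower half-planes. For $z=x+iy\in\HH^+$ put $I(z)=[x-y,x+y]$. We write $nI$ for the concentric dilate of an interval $I$, and $\av{g}_I$ for the mean of $g$ over $I$. The space $\BMO$ consists of complex functions on $\R$ modulo constants, with norm $\|\varphi\|_*=\sup_I\av{|\varphi-\av{\varphi}_I|}_I$.

We use the following standard facts (see \cite{St}, \cite{AIM}). By the John--Nirenberg inequality, for each $p<\infty$ the quantity $\sup_I\av{|e^{\psi-\av{\psi}_I}-1|^p}_I$ tends to $0$ with $\|\psi\|_*$. A weight $w$ is in $A_\infty$ if it satisfies a reverse H\"older inequality. The measure $\omega=w\,dx$ is then doubling, and
\begin{equation}\label{eq:ainf}
\frac{|X|}{|I|}\le C\Big(\frac{\omega(X)}{\omega(I)}\Big)^{c}\quad (X\subset I),\qquad \av{w}_I\le C\exp\av{\log w}_I .
\end{equation}
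A quasiconformal map $f$ of $\C$ is quasisymmetric: for some $\alpha\in(0,1)$ and $C$ depending only on its dilatation,
\begin{equation}\label{eq:qs}
\frac{|f(z')-f(z)|}{|f(z'')-f(z)|}\le C\max\{t^\alpha,t^{1/\alpha}\},\qquad t=\frac{|z'-z|}{|z''-z|}.
\end{equation}
Finally, if each point of a bounded set $X\subset\R$ is the center of a given closed interval, and the lengths are bounded, then some of these intervals cover $X$ with universally bounded overlap. We call them a \emph{Besicovitch cover}.

\subsection{Logarithms of derivatives}\label{ss:log}
We say that $\varphi\in\BMO$ \emph{has constants} $(q,L)$, where $q>1$, if
\begin{equation}\label{eq:const}
\av{|e^{\varphi}|^q}_I^{1/q}\le L\,|\av{e^{\varphi}}_I|
\end{equation}
for all intervals $I$. Such constants exist exactly when $\gamma_\varphi(x)=\int_0^x e^\varphi$ parametrizes a chord-arc curve and $|\gamma_\varphi'|\in A_\infty$. Let $\widetilde\cC$ be the set of these $\varphi$.

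Adding $2\pi i$ to $\varphi$ on a measurable set does not change $\gamma_\varphi$, so a branch has to be specified. The function $z\mapsto\av{e^\varphi}_{I(z)}$ has a continuous logarithm on $\HH^+$. Its vertical limits define, up to a constant, the canonical branch of $\log\gamma_\varphi'$. The space $\cC$ consists of those $\varphi\in\widetilde\cC$ which agree with this branch. Then $\cA$ is the set of real $\theta$ with $i\theta\in\cC$. Passing to boundary values makes $T_c$ a subspace of $\cC$, by Lavrentiev's theorem (see \cite{Zi}).

\begin{lemma}[Stability]\label{lem:stab}
Given $(q,L)$, there are $r>0$ and $(q',L')$ with the following property. If $\varphi$ has constants $(q,L)$ and $\|\psi\|_*\le r$, then $\varphi+\psi$ has constants $(q',L')$. Moreover, $\varphi+\psi\in\cC$ if and only if $\varphi\in\cC$.
\end{lemma}

\begin{proof}
For small $r$, the inequalities of H\"older and John--Nirenberg give
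$$
\av{|e^\varphi|\,|e^{\psi-\av{\psi}_I}-1|}_I\le \tfrac12|\av{e^\varphi}_I|.
$$
Hence $\av{e^{\varphi+\psi}}_I=e^{\av{\psi}_I}\av{e^\varphi}_I(1+e_I)$ with $|e_I|\le 1/2$. For $q'=(1+q)/2$ and small $r$, the same inequalities give
$$
\av{|e^{\varphi+\psi}|^{q'}}_I^{1/q'}\le 2|e^{\av{\psi}_I}|\av{|e^\varphi|^q}_I^{1/q}.
$$
So we may take $L'=4L$. Since $e_{I(x+iy)}\to0$ as $y\to0$ for almost every $x$, the canonical branch for $\varphi+\psi$ is the canonical branch for $\varphi$ plus $\psi$.
\end{proof}

In particular, $\cC$ is open, the points of a compact subset of $\cC$ have common constants, and a path in $\widetilde\cC$ which starts in $\cC$ stays in $\cC$.

\subsection{Carleson coefficients}
For $\mu\in L^\infty(\C)$ put
$$
\|\mu\|_c^2=\sup_I\frac1{|I|}\int_{I\times(-|I|,|I|)}\frac{|\mu|^2}{|y|}\,dx\,dy,\qquad \|\mu\|=\|\mu\|_\infty+\|\mu\|_c .
$$
Let $\cM$ be the set of $\mu$ with $\|\mu\|_\infty<1$ and $\|\mu\|_c<\infty$, topologized by $\|\cdot\|$. Let $f_\mu$ be the quasiconformal map of $\C$ with coefficient $\mu$ which fixes $0$ and $1$. We denote by $\cM_c$ the set of $\mu\in\cM$ such that $f_\mu(\R)$ is chord-arc. We denote by $\cW\subset\BMO$ the set of real $u$ with $e^u\in A_\infty$.

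The following theorem collects results of \cite{CM,Se2,FKP,AZ,SW}. In this form it is contained in the theorem of \cite{WM} that $\log\gamma'$ is a biholomorphic coordinate on the open subset of $T_b\times T_b$ formed by the chord-arc embeddings.

\begin{theorem}[Coifman--Meyer, Semmes, Wei--Matsuzaki]\label{thm:known}
\
\begin{itemize}
\item[(1)] The set $\cM_c$ is open in $\cM$. The formula $\Pi(\mu)=\log(f_\mu|_\R)'$ defines a continuous map $\Pi:\cM_c\to\cC$.
\item[(2)] For $\varphi\in\cC$ write $\gamma_\varphi=F_\pm\circ h_\pm$, where $F_\pm$ are conformal maps from $\HH^\pm$ onto the two sides of the curve fixing $\infty$, and $h_\pm$ are increasing homeomorphisms of $\R$. Then $\log h_\pm'$ belong to $\cW$ and depend continuously on $\varphi$.
\end{itemize}
\end{theorem}

If $\mu\in\cM_c$ vanishes on $\HH^-$, then $\Pi(\mu)\in T_c$. We also need a right inverse of $\Pi$, which is constructed in the Appendix.

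\begin{proposition}\label{prop:section}
There is a continuous map $\Sigma:\cC\to\cM_c$ with $\Pi\circ\Sigma=\mathrm{id}$. Each $\Sigma(\varphi)$ is uniformly continuous on $\HH^+$ and on $\HH^-$ for the hyperbolic metric. If $\varphi\in T_c$, then $\Sigma(\varphi)$ vanishes on $\HH^-$.
\end{proposition}

\section{Distortion between Lipschitz graphs}

In this section all coefficients have supremum norm at most $k<1$.

\subsection{Controlled coefficients}
For a coefficient $\lambda$ and $z=x+iy\in\HH^+$ put
$$
D_\lambda(z)=\frac{|f_\lambda(x+y)-f_\lambda(x-y)|}{2y}.
$$
By \eqref{eq:qs}, $D_\lambda$ changes by a bounded factor over a bounded hyperbolic distance.

An \emph{$\epsilon$-graph} is an $\epsilon$-Lipschitz function $b:\R\to[0,\infty)$, or the constant $\infty$. We always assume $\epsilon\le 1/100$. Fix a real exponent $q\neq0$. For $z_0=x_0+iy_0\in\HH^+$ and $x\in I(z_0)$ we define
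$$
R^b_{z_0}(x)=\sup\Big\{\Big(\frac{D_\lambda(x+iy)}{D_\lambda(z_0)}\Big)^q:\ y>0,\ \min\{b(x),y_0\}\le y\le y_0\Big\}.
$$
We say that $\lambda$ is \emph{$(q,B)$-controlled between} the graphs $a\geq b$ if $\av{R^b_{z_0}}_{I(z_0)}\le B$ whenever $y_0\le a(x_0)$. When $a=\infty$ and $b=0$ we say simply that $\lambda$ is \emph{$(q,B)$-controlled}.

\begin{lemma}\label{lem:basic}
Let $\lambda\in\cM$.
\begin{itemize}
\item[(1)] If $\lambda$ is $(q,B)$-controlled with $q>1$, then $\lambda\in\cM_c$ and $\Pi(\lambda)$ has constants $(q,B^{1/q})$.
\item[(2)] If $\lambda\in\cM_c$ and $\Pi(\lambda)$ has constants $(q,L)$, then $\lambda$ is $(q,B)$-controlled with $B=B(k,q,L)$.
\item[(3)] For each $q\neq0$ there are $\delta_0>0$ and $B$ such that $\|\lambda\|\le\delta_0$ implies the following: $\lambda\in\cM_c$, $\Pi(\lambda)$ has constants $(2,2)$, and $\lambda$ is $(q,B)$-controlled.
\end{itemize}
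\end{lemma}

\begin{proof}
(1) The functions $x\mapsto\av{f_\lambda}_{I(x+iy)}$ converge locally uniformly to $f_\lambda$ as $y\to0$, and their derivatives have modulus $D_\lambda(x+iy)$. By weak compactness in $L^q$, the map $f_\lambda$ is locally absolutely continuous on $\R$, and $\av{|f_\lambda'|^q}_{I(z_0)}\le BD_\lambda(z_0)^q$. This is \eqref{eq:const}.

(2) Let $I=I(z_0)$. For $x\in I$ and $y\le y_0$, the number $D_\lambda(x+iy)$ is at most the maximal function of $|f'_\lambda|1_{2I}$ at $x$. Now apply the maximal theorem, \eqref{eq:const} on $2I$, and \eqref{eq:qs}.

(3) By Theorem \ref{thm:known}, $\varphi=\Pi(\lambda)$ is defined and has small norm. By the John--Nirenberg inequality, $\varphi$ has constants $(2,2)$, and $D_\lambda(z)$ is comparable to $\exp\av{\Re\varphi}_{I(z)}$. By Jensen's inequality, $(R^0_{z_0})^{1/2}$ is at most a constant times the maximal function of $\exp(|q||\varphi-\av{\varphi}_I|/2)1_{2I}$. The maximal theorem in $L^2$ finishes the proof.
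\end{proof}

The next lemma lets us restart the estimate on a graph.

\begin{lemma}[Crossing a graph]\label{lem:cross}
Let $b,c$ be $\epsilon$-graphs, $z_0\in\HH^+$ and $I=I(z_0)$. Let $Q\geq 0$ be an upper bound for $\av{R^c_z}_{I(z)}$ over all $z=x+iy$ with $x\in I$ and $c(x)<y=\min\{b(x),y_0\}$. Then, with $C=C(k,q)$,
$$
\int_I R^c_{z_0}\le C\int_I R^b_{z_0}+CQ\int_{I\cap\{b>0\}}R^b_{z_0}.
$$
In particular, if $\lambda$ is $(q,B_1)$-controlled between $a$ and $b$, and $(q,B_2)$-controlled between $b$ and $c$, then it is $(q,CB_1(1+B_2))$-controlled between $a$ and $c$.
\end{lemma}

\begin{proof}
Put $b'=\min\{b,y_0\}$ and $X=\{x\in I:b'(x)>c(x)\}$. On $I\setminus X$ we have $R^c_{z_0}\le R^b_{z_0}$. Take a Besicovitch cover of $X$ by intervals $I_j=I(z_j)$, where $z_j=x_j+iy_j$, $x_j\in X$ and $y_j=b'(x_j)$.

On $I_j$ we have $|b'-y_j|\le\epsilon y_j$, so $b>0$ there. Put $m_j=(D_\lambda(z_j)/D_\lambda(z_0))^q$. Treating the heights above and below $y_j$ separately, we obtain on $I\cap I_j$
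$$
R^c_{z_0}\le CR^b_{z_0}+m_jR^c_{z_j},\qquad m_j\le CR^b_{z_0}.
$$
Since $|I\cap I_j|\ge|I_j|/2$, it follows that
$$
m_j\int_{I_j}R^c_{z_j}\le Qm_j|I_j|\le 2CQ\int_{I\cap I_j}R^b_{z_0}.
$$
We sum over $j$ and use the bounded overlap.
\end{proof}

\subsection{Two lemmas}
It is essential that the following estimate is linear in the area of $E$, although the dilatation is not small.

\begin{lemma}\label{lem:conf}
Let $g$ be a quasiconformal map of $\C$ whose coefficient is bounded by $k'<1$ and vanishes outside a measurable set $E$. If the disk $B(w,d)$ is disjoint from $E$, then the oscillation of $\log|g'|$ on $B(w,d/2)$ is at most
$$
Cd^{\beta}\int_E|\zeta-w|^{-2-\beta}\,dA(\zeta),
$$
where $\beta\in(0,1)$ and $C$ depend only on $k'$.
\end{lemma}

\begin{proof}
It is enough to bound $d\,|g''(w)/g'(w)|$ by this expression, since we can then apply the bound to the disks of radius $d/2$ centered in $B(w,d/2)$. Normalize so that $w=0$, $d=1$ and $g(z)=z+a_2z^2+\cdots$.

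The map $G(u)=a_2+1/g(1/u)$ equals $u+O(1/u)$ near $\infty$, and $G(0)=a_2$. Its coefficient vanishes outside $E^*=\{u:1/u\in E\}$, which lies in the closed unit disk. Choose $p>2$ such that the Beurling transform has norm less than $1/k'$ on $L^p$, and let $p'$ be the conjugate exponent. The formula for the principal solution \cite[Ch.~5]{AIM} says that $G(u)-u$ is the Cauchy transform of $\bar\partial G$, and that $\|\bar\partial G\|_p\le C|E^*|^{1/p}$. Since $|u|\le1$ on $E^*$,
$$
|a_2|\le\frac1\pi\int_{E^*}\frac{|\bar\partial G|}{|u|}\le C|E^*|^{1/p}\Big(\int_{E^*}|u|^{-p'}\Big)^{1/p'}\le C\int_{E^*}|u|^{-p'}=C\int_E|\zeta|^{p'-4}.
$$
Take $\beta=2-p'$.
\end{proof}

The second lemma is the classical exponential integrability of the Marcinkiewicz integral.

\begin{lemma}\label{lem:marc}
Let $J_j$ be subintervals of an interval $J$ with overlap at most $n_0$, let $u_j\in J_j$, and put
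$$
\mathfrak M(u)=\sum_j\frac{|J_j|^2}{(|J_j|+|u-u_j|)^2}.
$$
Then $|\{u\in J:\mathfrak M(u)>t\}|\le Ce^{-ct}|J|$, where $C$ and $c$ depend only on $n_0$.
\end{lemma}

\begin{proof}
Let $g\ge0$ have maximal function $Mg$, and let $n\ge2$ have conjugate exponent $n'$. Then
$$
\int\mathfrak M g\le C\sum_j|J_j|\inf_{J_j}Mg\le Cn_0\int_JMg\le Cn_0\,n|J|^{1/n}\|g\|_{n'}.
$$
Thus $\|\mathfrak M\|_n\le Cn_0\,n|J|^{1/n}$, and we sum the exponential series.
\end{proof}

\subsection{The comparison estimate}
We now show that a coefficient which agrees with a good coefficient between two flat graphs is itself good between them, whatever it does elsewhere.

\begin{proposition}[Comparison]\label{prop:comp}
Suppose that $\nu\in\cM_c$ is $(q_0,B)$-controlled, that $\Pi(\nu)$ has constants $(q_*,L)$, and that $0<q/q_0<1$. There are $\epsilon_0>0$ and $B_1$, depending only on $k,q_0,q,B,q_*,L$, with the following property. If $\epsilon\le\epsilon_0$, if $a\ge b$ are $\epsilon$-graphs, and if
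$$
\lambda=\nu\quad\text{on}\quad Z=\{x+iy:\ 4b(x)<|y|<a(x)/2\},
$$
then $\lambda$ is $(q,B_1)$-controlled between $a$ and $b$.
\end{proposition}

\begin{proof}
Write $f=f_\nu$, $g=f_\lambda\circ f^{-1}$ and $E=\{\lambda\neq\nu\}$. The coefficient of $g$ is bounded by $2k/(1+k^2)$ and vanishes outside $f(E)$. Let $\omega=|f'|\,dx$ and $\sigma(x)=\int_0^x|f'|$. For every interval $J$, the length $\omega(J)$ is comparable to the distance between the endpoints of $f(J)$. The constants below, including those implicit in $\lesssim$ and $\asymp$, depend only on $k,q_*,L$. In particular they do not depend on $\epsilon$.

We will use the estimate
\begin{equation}\label{eq:strip}
\operatorname{area}f(J\times[-h,h])\lesssim (h/|J|)^\alpha\,\omega(J)^2\qquad(0<h\le|J|).
\end{equation}
To see it, divide $J$ into intervals $J'$ of length comparable to $h$. By \eqref{eq:qs}, the image of $J'\times[-h,h]$ has area $\lesssim\omega(J')^2$, and $\omega(J')\lesssim(h/|J|)^\alpha\omega(J)$. Summing over $J'$ gives \eqref{eq:strip}.

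Fix $z_0=x_0+iy_0$ with $y_0\le a(x_0)$, and put $I=I(z_0)$. We may assume that $b$ is finite. The function $r=b/(8\epsilon)$ is $1/8$-Lipschitz. Take a Besicovitch cover of $\{x'\in2I:0<r(x')\le y_0\}$ by intervals $W_j=[x_j-r_j,x_j+r_j]\subset 3I$, where $r_j=r(x_j)$. Let $\mathfrak M$ be the function of Lemma \ref{lem:marc} for the intervals $\sigma(W_j)\subset\sigma(3I)$ and the points $\sigma(x_j)$.

\medskip
\noindent{\bf Claim.} For $x\in I$ and $y>0$ with $\min\{b(x),y_0\}\le y\le y_0$,
\begin{equation}\label{eq:claim}
\Big|\log\frac{D_\lambda(x+iy)}{D_\lambda(z_0)}-\log\frac{D_\nu(x+iy)}{D_\nu(z_0)}\Big|\le C+C\epsilon^\alpha\,\mathfrak M(\sigma(x)).
\end{equation}

\begin{proof}[Proof of the Claim]
Put $y_1=y_0/10$. Changing heights by bounded factors costs only a constant. So we may assume $10b(x)\le y\le y_1$ and replace $z_0$ by $x+iy_1$ in \eqref{eq:claim}.

For $y\le t\le y_1$ put $w(t)=f(x+it)$ and $d(t)=|f(x+t)-f(x-t)|$. The disk $B(x+it,t/2)$ lies in $Z$, so it is disjoint from $E$. By \eqref{eq:qs}, $g$ is conformal on a disk $B(w(t),cd(t))$, and
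$$
|\zeta-w(t)|\gtrsim d(t)+R(\zeta)\quad\text{for }\zeta\in f(E),\qquad\text{where }R(\zeta)=|\zeta-f(x)|.
$$
Koebe's theorem and \eqref{eq:qs} give
$$
|g'(w(t))|\asymp D_\lambda(x+it)/D_\nu(x+it).
$$

Choose $\kappa\in(0,1)$, depending only on $k$, such that $w(t')\in B(w(t),cd(t)/2)$ when $\kappa t\le t'\le t$. Apply Lemma \ref{lem:conf} at the heights $t_n=\kappa^ny_1\ge y$ and add the results. By \eqref{eq:qs}, the numbers $d(t_n)$ decrease at a geometric rate. Therefore
$$
\sum_n\frac{d(t_n)^\beta}{(d(t_n)+R)^{2+\beta}}\lesssim \mathsf k(R):=\min\big\{d(y)^{-2},\ R^{-2},\ d(y_1)^\beta R^{-2-\beta}\big\}.
$$
It remains to bound $\int_{f(E)}\mathsf k(R)\,dA$ by the right-hand side of \eqref{eq:claim}. We divide the points $z'=x'+iy'\in E$ into four cases.

\smallskip
\noindent{\bf Case 1.} $|z'-x|\le y$. The image of this disk has area $\lesssim d(y)^2$, so the contribution is bounded.

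\smallskip
\noindent{\bf Case 2.} $|z'-x|\ge y_1$. Here $R\gtrsim d(y_1)$, so the third term in $\mathsf k$ gives a bounded contribution.

\smallskip
In the remaining cases $y<|z'-x|<y_1$. Then $|y'|<a(x')/2$, and $z'\notin Z$ forces $|y'|\le 4b(x')$.

\smallskip
\noindent{\bf Case 3.} $y<|z'-x|<y_1$ and $|z'-x|\le b(x)/\epsilon$. Then $|y'|\le 8b(x)\le y$. By \eqref{eq:strip}, the points with $2^ny<|z'-x|\le2^{n+1}y$ have an image of area $\lesssim2^{-n\alpha}d(2^ny)^2$. On this image $R\gtrsim d(2^ny)$. The sum over $n\geq 0$ is bounded.

\smallskip
\noindent{\bf Case 4.} $y<|z'-x|<y_1$ and $|z'-x|>b(x)/\epsilon$. Then $b(x')\le2\epsilon|z'-x|$, that is, $r(x')\le|z'-x|/4$. Ignoring real $z'$, we have $x'\in W_j$ for some $j$. Since $7r_j/8\le r(x')\le 9r_j/8$, we get
$$
|y'|\le36\epsilon r_j,\qquad |z'-x|\gtrsim r_j+|x-x_j|.
$$
The second inequality gives $R\gtrsim\omega(W_j)+|\sigma(x)-\sigma(x_j)|$. By the first inequality and \eqref{eq:strip}, the image of these points has area $\lesssim\epsilon^\alpha\omega(W_j)^2$. So the total contribution is $\lesssim\epsilon^\alpha\mathfrak M(\sigma(x))$.
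\end{proof}

We continue the proof of the proposition. By Lemma \ref{lem:marc} and \eqref{eq:ainf} on $3I$,
$$
|\{x\in I:\mathfrak M(\sigma(x))>t\}|\le Ce^{-c't}|I|.
$$
Hence, for any given $p<\infty$, the mean of $\exp(pC|q|\epsilon^\alpha\,\mathfrak M\circ\sigma)$ over $I$ is bounded once $\epsilon$ is small enough. Take $p$ conjugate to $q_0/q$. Then \eqref{eq:claim}, H\"older's inequality and the control of $\nu$ give $\av{R^b_{z_0}}_I\le B_1$ for $\lambda$.
\end{proof}

\section{The chord-arc space is contractible}

In this section we fix a compact set $\cK\subset\cC$ and write $\mu_\varphi=\Sigma(\varphi)$ for $\varphi\in\cK$. We put $k=\max_{\cK}\|\mu_\varphi\|_\infty<1$.

\subsection{Layers}

\begin{lemma}\label{lem:layers}
Let $\delta>0$ and $0<\epsilon\le1/100$. There are a continuous function $A:\C\setminus\R\to\R$ and $\epsilon$-graphs $\rho_s$ $(s\in\R)$, nonincreasing in $s$, with the following properties.
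\begin{itemize}
\item[(1)] $A(x+iy)>s$ if and only if $|y|<\rho_s(x)$.
\item[(2)] If $Z_s=\{x+iy:4\rho_{s+1}(x)<|y|<\rho_s(x)/2\}$, then $\|\mu_\varphi1_{Z_s}\|\le\delta$ for all $\varphi\in\cK$ and all $s$.
\item[(3)] There is $C_1$ such that, for all $z_0\in\HH^+$, $N\ge2$ and $s=A(z_0)-1$,
$$
|\{x\in I(z_0):\rho_{s+N}(x)>0\}|\le C_1|I(z_0)|/N .
$$
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\mu_1,\dots,\mu_n\in\Sigma(\cK)$ such that every $\mu_\varphi$ is within $\delta/2$ of one of them. For a large number $\Lambda$, define a measure on $\HH^+$ by
$$
dm=\Lambda\sum_{j=1}^n\big(|\mu_j(\zeta)|^2+|\mu_j(\bar\zeta)|^2\big)\frac{d\xi\,d\eta}{\eta^2},\qquad\zeta=\xi+i\eta .
$$
For $z=x+iy$ with $y\geq0$ let $V(z)=\{\zeta\in\HH^+:\eta\ge y+\epsilon|\xi-x|\}$. For $z\in\HH^+$ put
$$
A(z)=A(\bar z)=\int(1_{V(z)}-1_{V(i)})\,dm .
$$
The horizontal sections of the symmetric difference of the two cones have bounded length, locally uniformly in $z$. Hence the integral converges and $A$ is continuous.

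If $z'\in V(z)$, then $V(z')\subset V(z)$ and $A(z')\le A(z)$. It follows that
$$
\rho_s(x)=\sup\{y>0:A(x+iy)>s\},\qquad\text{with }\sup\emptyset=0,
$$
is an $\epsilon$-graph and that (1) holds.

For (2), let $Z_s'=\{\zeta:2\rho_{s+1}(\xi)<\eta<\rho_s(\xi)\}$ and $\Gamma(x)=\{\zeta:|\xi-x|<\eta\}$. If $\zeta\in Z_s'\cap\Gamma(x)$, then
$$
\rho_{s+1}(x)<(\tfrac12+\epsilon)\eta,\qquad \rho_s(x)>\eta-\epsilon|\xi-x|.
$$
So $\zeta\in V(x+iy_1)\setminus V(x+iy_2)$ for some $\rho_{s+1}(x)<y_1<y_2<\rho_s(x)$. These sets increase as $y_1$ decreases and $y_2$ increases. Their measures are $A(x+iy_1)-A(x+iy_2)\le1$. Therefore
\begin{equation}\label{eq:cone}
m(Z_s'\cap\Gamma(x))\le1\qquad\text{for all }x\in\R .
\end{equation}
Integrating \eqref{eq:cone} over $x\in3I$ gives $\|\mu_j1_{Z_s}\|_c^2\le3/(2\Lambda)$.

If $z=x+iy\in Z_s\cap\HH^+$, then $B(z,y/10)\subset Z_s'\cap\Gamma(x)$. By \eqref{eq:cone}, the integral of $|\mu_j|^2$ for the hyperbolic area is at most $1/\Lambda$ on this disk and on its mirror image. Since $\mu_j$ is uniformly continuous, $\|\mu_j1_{Z_s}\|_\infty$ tends to $0$ as $\Lambda\to\infty$, uniformly in $s$. For large $\Lambda$ we get $\|\mu_j1_{Z_s}\|\le\delta/2$, which implies (2).

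For (3), let $I=I(z_0)$. If $\rho_{s+N}(x)>0$, then $m(V(x)\setminus V(z_0))>N-1$. By Chebyshev's inequality, it suffices to bound the mean of $m(V(x)\setminus V(z_0))$ over $x\in I$, uniformly in $z_0$. At heights $\eta\ge y_0$, the sections of $V(x)\setminus V(z_0)$ have length $O(y_0/\epsilon)$, so this part has bounded measure. For the part at heights $\eta<y_0$, Fubini's theorem bounds the integral over $x\in I$ by
$$
\frac2\epsilon\int_{\{\eta<y_0,\ |\xi-x_0|\le2y_0/\epsilon\}}\eta\,dm .
$$
This is $O(|I|)$ because $\|\mu_j\|_c<\infty$.
\end{proof}

\subsection{The deformation}
For $N\ge2$ and $0\le t\le1$ define $\chi_t:\R\to[0,1]$ by
$$
\chi_t(s)=\max\Big\{0,\ \min\big\{1,\ \operatorname{dist}(s,N\mathbb Z)+1-t(N/2+1)\big\}\Big\}.
$$
Then $\chi_0\equiv1$, $\chi_1\equiv0$, and $t\mapsto\chi_t$ is continuous in the supremum norm. For each $t$, any interval of length $N$ is a union of at most nine consecutive intervals such that each of them either has length at most $1$ or has $\chi_t$ identically $0$ or identically $1$ on it.

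With $A$ as in Lemma \ref{lem:layers}, we set
$$
\mu_{\varphi,t}=(\chi_t\circ A)\,\mu_\varphi .
$$
This is a continuous map $\cK\times[0,1]\to\cM$. It satisfies $\mu_{\varphi,0}=\mu_\varphi$, $\mu_{\varphi,1}=0$ and $\|\mu_{\varphi,t}\|_\infty\le k$.

\begin{proposition}[Uniform control]\label{prop:main}
Suppose that all $\mu_\varphi$, $\varphi\in\cK$, are $(q_0,B)$-controlled, and let $0<q/q_0<1$. There is $B'$ with the following property. If $\delta$ and $\epsilon$ are small enough, and $N$ is then chosen large enough, all $\mu_{\varphi,t}$ are $(q,B')$-controlled. The number $B'$ does not depend on $\delta$, $\epsilon$ or $N$.
\end{proposition}

\begin{proof}
Put $q_1=(q+q_0)/2$ and fix $\lambda=\mu_{\varphi,t}$. Let $\delta$ be so small that Lemma \ref{lem:basic}(3) applies with the exponent $q_0$.

\medskip
\noindent{\bf Claim.} If $\epsilon$ is small enough, then for every $s$ the coefficient $\lambda$ is $(q_1,B_2)$-controlled between $\rho_s$ and $\rho_{s+N}$. Here $B_2$ is independent of $\varphi,t,s,\delta,\epsilon,N$.

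\begin{proof}[Proof of the Claim]
Divide $[s,s+N]$ into at most nine intervals as above, and let $[s',s'']$ be one of them. Put $a=\rho_{s'}$, $b=\rho_{s''}$ and $Z=\{4b<|y|<a/2\}$. On $Z$ we have $s'<A\le s''$. We choose a coefficient $\nu$ which equals $\lambda$ on $Z$:
\begin{itemize}
\item if $\chi_t\equiv1$ on $[s',s'']$, take $\nu=\mu_\varphi$;
\item if $\chi_t\equiv0$ on $[s',s'']$, take $\nu=0$;
\item if $s''\le s'+1$, then $Z\subset Z_{s'}$, and we take $\nu=\lambda1_{Z_{s'}}$.
\end{itemize}
In the last two cases $\|\nu\|\le\delta$. So in all cases $\nu$ satisfies the hypotheses of Proposition \ref{prop:comp} with uniform constants. For small $\epsilon$, it follows that $\lambda$ is controlled between $a$ and $b$, with exponent $q_1$ and a uniform constant. At most eight applications of Lemma \ref{lem:cross} prove the Claim.
\end{proof}

From now on the functions $R$ refer to $\lambda$ and the exponent $q$. Fix $0<\eta<Y$, regard $\eta$ as a constant graph, and put
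$$
Q=\sup\{\av{R^\eta_z}_{I(z)}:\ \eta\le\Im z\le Y\}.
$$
This is finite by \eqref{eq:qs}. Let $\eta\le\Im z_0\le Y$, and put $I=I(z_0)$, $s=A(z_0)-1$ and $b=\rho_{s+N}$. Then $y_0<\rho_s(x_0)$, so the Claim gives $\av{(R^b_{z_0})^{q_1/q}}_I\le B_2$. Apply Lemma \ref{lem:cross} with $c=\eta$, and then H\"older's inequality and Lemma \ref{lem:layers}(3). We obtain
$$
\av{R^\eta_{z_0}}_I\le CB_2^{q/q_1}+CQB_2^{q/q_1}\,(C_1/N)^{1-q/q_1}.
$$
The constant $C_1$ does not depend on $N$. For large $N$ the last term is therefore at most $Q/2$. Taking the supremum over $z_0$ gives $Q\le 2CB_2^{q/q_1}=:B'$. Finally let $\eta\to0$ and $Y\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\cK\subset\cC$ be compact. Its points have common constants $(q_0,L)$. By Lemma \ref{lem:basic}(2), the coefficients $\mu_\varphi$ are $(q_0,B)$-controlled for some $B$. Apply Proposition \ref{prop:main} with $1<q<q_0$. By Lemma \ref{lem:basic}(1), all $\mu_{\varphi,t}$ belong to $\cM_c$. By Theorem \ref{thm:known}, the map
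$$
(\varphi,t)\mapsto\Pi(\mu_{\varphi,t})
$$
is a homotopy in $\cC$ from the inclusion of $\cK$ to the constant map $0$. If $\cK\subset T_c$, then all $\mu_{\varphi,t}$ vanish on $\HH^-$, and the homotopy takes its values in $T_c$.

Thus $\cC$ and $T_c$ are path connected and all their homotopy groups vanish. Both are open subsets of Banach spaces, so they are contractible \cite{Pal}. \qed

\medskip
For $\varphi\in T_c$, the path $t\mapsto\mu_{\varphi,t}$ is continuous in $L^\infty$, and hence it gives a continuous path in $T(\HH)$. By \cite[Theorem 1]{MS}, the earthquake measures of the corresponding weldings vary continuously in the Fr\'echet topology. This proves Corollary \ref{cor:eq}.

\section{Arclength parametrizations}

The homotopy of the previous section does not preserve the condition $|\gamma'|=1$. We correct it in two steps. First we make the speed bounded, and then we restore unit speed by corrugation.

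\subsection{A choice of signs}

\begin{lemma}\label{lem:sign}
Let $w_1,\dots,w_n,v_1,\dots,v_n$ be complex measurable functions on $\R$ which are bounded by $1$, and let $\eta>0$. There is a measurable function $s:\R\to\{-1,1\}$ such that every interval $I$ satisfies at least one of the following conditions.
\begin{itemize}
\item[(1)] $\av{|w_j-\av{w_j}_I|}_I\le\eta$ for all $j$.
\item[(2)] $|\av{sv_j}_I|\le\eta$ for all $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $O_0=\R$. For $m\ge1$ let $O_m$ be the union of the open intervals of length at most $2^{-m}$ for which (1) fails. These sets decrease, and their intersection is a null set by Lebesgue's differentiation theorem. Hence the sets $X_m=O_m\setminus O_{m+1}$ partition $\R$ up to a null set.

For each $m$ divide $\R$ into consecutive intervals $J$ of length $2^{-m}\eta/8$. By Lyapunov's convexity theorem, we can choose $s=\pm1$ on each set $X_m\cap J$ so that $\int_{X_m\cap J}sv_j=0$ for all $j$.

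Suppose that (1) fails for an open interval $I$. Let $l=0$ if $|I|>1/2$, and otherwise define $l$ by $2^{-l-1}<|I|\le2^{-l}$. Then $I\subset O_l$, so only the sets $X_m$ with $m\ge l$ meet $I$. For each such $m$, only the two intervals $J$ at the ends of $I$ contribute to $\int_{I\cap X_m}sv_j$. Therefore
$$
\Big|\int_Isv_j\Big|\le\sum_{m\ge l}2\cdot2^{-m}\eta/8=2^{-l-1}\eta\le\eta|I|. \qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:arc}}
Let $K\subset\cA$ be compact, and put $\cK=iK\subset\cC$ and $P=K\times[0,1]$. As before, it suffices to contract $K$ in $\cA$. For $\varphi\in\cK$, the ratio of any two values of $D_{\mu_\varphi}$ is at most a common chord-arc constant $L$. So $\mu_\varphi$ is $(q_0,L^{|q_0|})$-controlled for every $q_0\neq0$.

\medskip
\noindent{\bf Step 1: bounded speed.}
Proposition \ref{prop:main} with $(q_0,q)=(4,2)$ gives a number $B'$ which is independent of $\delta,\epsilon,N$. Let $r$ and $(q',L')$ be given by Lemma \ref{lem:stab} for the constants $(2,\sqrt{B'})$.

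We recall the theorem of Garnett and Jones \cite{GJ}. There is an absolute constant $C_0$ such that, if $u$ is real and $\sup_I\av{e^{n|u-\av{u}_I|}}_I<\infty$, then the distance in $\BMO$ from $u$ to $L^\infty$ is at most $C_0/n$.

Fix $n>C_0/r$. Choose $\delta,\epsilon$, and then $N$, so that Proposition \ref{prop:main} applies simultaneously to the three pairs $(4,2)$, $(2n,n)$ and $(-2n,-n)$. For $p=(\theta,t)\in P$ write
$$
\Pi(\mu_{i\theta,t})=u_p+i\theta_p .
$$
This function has constants $(2,\sqrt{B'})$ and depends continuously on $p$. We have $u_p=0$ when $t\in\{0,1\}$. Also $\theta_p=\theta$ when $t=0$, and $\theta_p=0$ when $t=1$.

Letting $y\to0$ in the definition of control, with the exponents $\pm n$, shows that $\sup_I\av{e^{n|u_p-\av{u_p}_I|}}_I<\infty$. Hence $u_p$ is at distance less than $r$ from $L^\infty$.

Each point of $P$ thus has a neighborhood on which $\|u_p-b\|_*<r$ for one fixed real function $b\in L^\infty$. We take $b=0$ at the points with $t\in\{0,1\}$, and at the other points we take neighborhoods which avoid $t\in\{0,1\}$. A partition of unity gives a continuous map $p\mapsto b_p\in L^\infty$ such that $\|u_p-b_p\|_*<r$, and $b_p=0$ when $t\in\{0,1\}$. Replacing $b_p$ by $b_p-\|b_p\|_\infty$, we also arrange $b_p\le0$.

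By Lemma \ref{lem:stab}, $b_p+i\theta_p$ has constants $(q',L')$. Since the $b_p$ are uniformly bounded, there is $c\in(0,1]$ such that $w_p=e^{b_p+i\theta_p}$ satisfies
\begin{equation}\label{eq:bilip}
|\av{w_p}_I|\ge c\quad\text{for all }I,\qquad c\le|w_p|\le1\quad\text{almost everywhere}.
\end{equation}

\medskip
\noindent{\bf Step 2: unit speed.}
Put $\alpha_p=\arccos e^{b_p}$ and $v_p=ie^{i\theta_p}\sin\alpha_p$. The map $p\mapsto\alpha_p$ is continuous in $L^\infty$, and $\alpha_p=0$ when $t\in\{0,1\}$.

Let $\eta=c^2/6$. Choose $p_1,\dots,p_l\in P$ such that for each $p$ there is $j$ with $\|\theta_p-\theta_{p_j}\|_*\le\eta$ and $\|\alpha_p-\alpha_{p_j}\|_\infty\le\eta$. Let $s$ be given by Lemma \ref{lem:sign} for the functions $w_{p_j}$ and $v_{p_j}$. We define
$$
\tilde\theta_p=\theta_p+s\,\alpha_p,\qquad\text{so that}\qquad T_p:=e^{i\tilde\theta_p}=w_p+s\,v_p .
$$

Fix $p$, the corresponding $j$, and an interval $I$. For $\zeta=\exp(i\av{\theta_p-\theta_{p_j}}_I)$ we have
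$$
\av{|w_p-\zeta w_{p_j}|}_I\le2\eta,\qquad\av{|v_p-\zeta v_{p_j}|}_I\le2\eta .
$$
If $I$ satisfies (2) of Lemma \ref{lem:sign}, then $|\av{sv_p}_I|\le3\eta$, and \eqref{eq:bilip} gives $|\av{T_p}_I|\ge c-3\eta$. If $I$ satisfies (1), then $\av{|w_p-e|}_I\le3\eta$ for the constant $e=\zeta\av{w_{p_j}}_I$, and $|e|\le 1$. Since $\Re(T_p\overline{w_p})=|w_p|^2\ge c^2$ almost everywhere, we get $\Re(\av{T_p}_I\,\bar e)\ge c^2-3\eta$.

In both cases $|\av{T_p}_I|\ge c^2/2$. Hence $i\tilde\theta_p\in\widetilde\cC$ for all $p$. The map $p\mapsto\tilde\theta_p$ is continuous in $\BMO$. It equals $\theta$ at $t=0$ and $0$ at $t=1$. By Lemma \ref{lem:stab} it takes its values in $\cA$, so it contracts $K$ in $\cA$. \qed

\subsection{Proof of Theorem \ref{thm:fact}}
We use the following extension lemma, which is of a type studied by Tukia and V\"ais\"al\"a \cite{TV}.

\begin{lemma}\label{lem:ext}
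For every $\eta>0$ there is $\delta>0$ with the following property. Let $\Gamma\subset\C$ be closed, connected and unbounded. Let $g$ be a $(1+\delta)$-quasiconformal map of $\C$ which is $(1+\delta)$-biLipschitz on $\Gamma$. Then $g|_\Gamma$ extends to a $(1+\eta)$-biLipschitz homeomorphism of $\C$.
\end{lemma}

\begin{proof}
Put $d(z)=\operatorname{dist}(z,\Gamma)$ and let $\tau>0$ be small. By normal families, if $\delta\le\tau$ is small enough, then on each disk $B(z,3R)$ there is a complex affine map $S$ with $|g-S|\le\tau|S'|R$. If $R\ge d(z)$, the disk contains two points of $\Gamma$ at distance $R$ from each other, and therefore $\big||S'|-1\big|\le C\tau$.

Let $r$ be a smooth function on $\C\setminus\Gamma$ with $d/C\le r\le d$ and $|\nabla r|\le C$. Let $\phi$ be a smooth radial probability density supported in the unit disk. Put $G=g$ on $\Gamma$, and off $\Gamma$ put
$$
G(z)=\int g(z+r(z)w)\,\phi(w)\,dA(w).
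$$
This averaging fixes affine maps. Taking $R=d(z)$, we get $|G(z)-g(z)|\le C\tau d(z)$, and $\|DG-S'\|\le C\tau$ on $B(z,d(z)/2)$. Thus
$$
\big||G(z)-G(z')|-|z-z'|\big|\le C\tau|z-z'|
$$
when $|z-z'|\le d(z)/2$. When $|z-z'|>d(z)/2$, the same inequality follows from the affine approximation with $R=2|z-z'|$, because $d(z')\le3|z-z'|$. So $G$ is $(1+C\tau)$-biLipschitz. Its image is open and closed, hence equal to $\C$.
\end{proof}

Write the given embedding as $\gamma=\gamma_0\circ h$, where $\gamma_0$ is an arclength parametrization and $h$ is an increasing biLipschitz homeomorphism of $\R$. Subdividing the path $(1-t)\,\mathrm{id}+th$ finely enough factors $h$ into $(1+\eta)$-biLipschitz homeomorphisms $h_j$ of $\R$. Each extends to the plane by $x+iy\mapsto h_j(x)+iy$.

By Theorem \ref{thm:arc} there is a path $\theta_t$ in $\cA$ from $0$ to the angle function of $\gamma_0$. The curves $\gamma_t^*=\gamma_{i\theta_t}$ have a common chord-arc constant $L$. For all intervals $I$,
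$$
\big||\av{e^{i\theta_t}}_I|-|\av{e^{i\theta_{t'}}}_I|\big|\le\|\theta_t-\theta_{t'}\|_*,\qquad|\av{e^{i\theta_t}}_I|\ge1/L .
$$
So $\gamma^*_{t'}\circ(\gamma^*_t)^{-1}$ is $(1+\delta)$-biLipschitz when $|t-t'|$ is small. Up to similarities, this map is the restriction of $f_{\Sigma(i\theta_{t'})}\circ f_{\Sigma(i\theta_t)}^{-1}$. By the continuity of $\Sigma$, the latter is $(1+\delta)$-quasiconformal when $|t-t'|$ is small. We apply Lemma \ref{lem:ext} along a fine subdivision of $[0,1]$. This factors $\gamma_0$ up to a rigid motion, and a rigid motion is itself an admissible factor. \qed

\section{Appendix: The Beurling--Ahlfors extension}

In this section we prove Proposition \ref{prop:section}. The Carleson estimate for extensions of this kind is due to Fefferman, Kenig and Pipher \cite{FKP}. We give a direct proof because we need continuous dependence.

\subsection{The coefficient}
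Let $u\in\cW$ and $h(x)=\int_0^xe^u$. Put $\kappa(t)=\frac12+i\operatorname{sgn}t$. The Beurling--Ahlfors extension \cite{BA}
$$
F(x+iy)=\int_{-1}^1h(x+ty)\kappa(t)\,dt
$$
is a quasiconformal self-map of $\HH^+$, and it is the identity when $h$ is. Put $\kappa_\pm(t)=(1\pm it)\kappa(t)$ and
$$
W^\pm(x+iy)=\int_{-1}^1W(x+ty)\kappa_\pm(t)\,dt .
$$
For $W=e^u$ we have $2\bar\partial F=W^+$ and $2\partial F=W^-$. So the coefficient of $F$ is $\nu_u=W^+/W^-$. Note that $\int_{-1}^1\kappa_+=0$, and that $|W^-(z)|\ge|F_x(z)|\ge\av{e^u}_{I(z)}$.

Integration by parts shows that $\nu_u(z)$ is a continuous function of the rescaled map $t\mapsto(h(x+ty)-h(x))/(h(x+y)-h(x))$. These maps form a relatively compact family by quasisymmetry. Hence $\nu_u$ is uniformly continuous in the hyperbolic metric.

\begin{lemma}\label{lem:BA}
The map $u\mapsto\nu_u$ is continuous from $\cW$ to $\cM$, where $\nu_u$ is extended by $0$ to $\HH^-$.
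\end{lemma}

\begin{proof}
Fix $u\in\cW$, and let $W=e^{u+v}$, where $v$ is complex and $\|v\|_*<r$. For small $r$, the proof of Lemma \ref{lem:stab} gives two facts with uniform constants. First, $|W|$ satisfies a reverse H\"older inequality with some exponent $q\in(1,2]$. Second, $|W^-(z)|\gtrsim\av{|W|}_{I(z)}$. Thus $\nu=W^+/W^-$ is holomorphic in $v$ at each point, and
$$
|\nu(z)|\lesssim|W^+(z)|/\av{|W|}_{I(z)}\lesssim1 .
$$
If $\|\nu\|_c$ is also bounded uniformly in $v$, then Cauchy's formula and Minkowski's inequality show that $v\mapsto\nu$ is Lipschitz for $\|\cdot\|$ near $0$. It therefore remains to bound $\|\nu\|_c$.

For an interval $I$ and $x\in I$, let $\Gamma_I(x)=\{\xi+i\eta:|\xi-x|<2\eta,\ \eta\le|I|\}$ and
$$
S_I(x)^2=\int_{\Gamma_I(x)}|W^+|^2\,\frac{d\xi\,d\eta}{\eta^2}.
$$
The kernel $\kappa_+1_{[-1,1]}$ has mean zero, compact support and bounded variation. Its conical square function is therefore bounded on $L^2$, and it satisfies H\"ormander's condition with the majorant $C|\tau|^{1/2}|x|^{-3/2}$ for a translation by $\tau$. So it is bounded on $L^q$ (see \cite[Ch.~I]{St}). This gives
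$$
\av{S_I^q}_I\lesssim\av{|W|^q}_{7I}\lesssim\av{|W|}_I^q .
$$
Also $\log|W|$ has bounded BMO norm. By Jensen's inequality, the maximal theorem and \eqref{eq:ainf}, we have $\av{|W|}_{I(\zeta)}\gtrsim\av{|W|}_I$ for all $\zeta\in\Gamma_I(x)$, provided that $x$ avoids a set of measure $|I|/4$. Hence there is $G\subset I$ with $|G|\ge|I|/2$ such that
$$
\int_{\Gamma_I(x)}|\nu|^2\,\frac{d\xi\,d\eta}{\eta^2}\le C\qquad(x\in G).
$$

Let $J_j$ be the maximal dyadic subintervals of $I$ in which $G$ has density less than $1/4$. Then $\sum|J_j|\le\frac23|I|$. A point $\xi+i\eta$ of the square over $I$ which lies in no square over a $J_j$ belongs to $\Gamma_I(x)$ for a set of $x\in G$ of measure at least $\eta/4$. So the integral of $|\nu|^2/\eta$ over all such points is at most $4C|I|$.

Let $M=\|\nu1_{\{\eta>\eta_0\}}\|_c^2$, which is finite for $\eta_0>0$. We have shown that $M\le4C+\frac23M$. Thus $M\le12C$, and we let $\eta_0\to0$.
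\end{proof}

\subsection{Proof of Proposition \ref{prop:section}}
Let $\varphi\in\cC$, and let $F_\pm$, $h_\pm$ be as in Theorem \ref{thm:known}(2). Put $u_\pm=\log h_\pm'$. Define $\Sigma(\varphi)$ to be $\nu_{u_+}(z)$ on $\HH^+$ and $\overline{\nu_{u_-}(\bar z)}$ on $\HH^-$. By Theorem \ref{thm:known}(2) and Lemma \ref{lem:BA}, $\Sigma$ is continuous.

The compositions of $F_\pm$ with the extensions of $h_\pm$ fit together to a quasiconformal map of $\C$. This map extends $\gamma_\varphi$ and has coefficient $\Sigma(\varphi)$. Hence $\Sigma(\varphi)\in\cM_c$ and $\Pi(\Sigma(\varphi))=\varphi$. If $\varphi\in T_c$, then $h_-$ is affine, and $\Sigma(\varphi)$ vanishes on $\HH^-$. \qed

\end{document}
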